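# One boundary patch determines a time-dependent geometry for the nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a Schrödinger equation with a Kerr-type nonlinearity on a compact connected manifold of dimension at least two. The manifold is unknown, as are the metric, the potentials and the nonlinearity, which depend smoothly on space and time. We prove that the Dirichlet-to-Neumann map, with inputs and outputs on the same arbitrarily small boundary patch, determines them up to the natural gauge. There is no geometric hypothesis, and no coefficient is assumed known near the boundary. The proof uses cascades of resonant wave collisions, which also reach regions that no ray from the patch enters.

## 1. Introduction

### 1.1 Results

Let $M$ be a compact connected smooth manifold of dimension $n\ge2$, with nonempty boundary and interior $M^\circ$. On $[0,T]\times M$ let
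$$P=i\partial_t+\Delta_{g(t)}+iX(t)+q(t,x),\qquad N(t,x,z)=F(t,x,|z|^2)\,z .$$
Here $g(t)$ is a Riemannian metric, $X(t)$ is a real vector field, and $q$ and $F(t,x,\rho)$ are complex valued. All are smooth. We assume
$$F(t,x,0)=0,\qquad \beta(t,x):=\partial_\rho F(t,x,0)\ne0\quad\text{on }[0,T]\times M. \tag{1}$$
This covers the Gross–Pitaevskii, cubic–quintic and saturable equations with arbitrary electromagnetic potentials.

Let $\Gamma\subset\partial M$ be nonempty and open. Call $f\in C_c^\infty((0,T)\times\Gamma)$ *admissible* if $\|f\|_{C^{m_0}}<\delta$, where $m_0$ is any fixed sufficiently large integer and $\delta$ is sufficiently small. Then
$$Pu+N(t,x,u)=0,\qquad u|_{\partial M}=f,\qquad u|_{t=0}=0 \tag{2}$$
has a unique smooth solution $u_f$ (Lemma 4). Put
$$\Lambda f=(\partial_\nu u_f+\eta u_f)|_{(0,T)\times\Gamma},$$
where $\nu$ is the outward unit normal of $g(t)$. The smooth function $\eta$ allows for magnetic normal derivatives. We call $(M,g,X,q,F,\eta)$ a *system*.

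**Theorem 1.** *Let two systems satisfy (1), and let $\Gamma$ be a common nonempty open subset of their boundaries. Suppose $\Lambda_1f=\Lambda_2f$ for all admissible $f$. Then there are a smooth family of diffeomorphisms $\Phi_t:M_1\to M_2$, $0<t<T$, and a smooth function $c$ on $(0,T)\times M_1$, with*
$$|c|=1,\qquad c|_\Gamma=1,\qquad \Phi_t|_\Gamma=\mathrm{id},$$
*such that the operator $(\mathcal Cw)(t,x)=c(t,x)\,w(t,\Phi_t(x))$ satisfies*
$$P_1\mathcal C=\mathcal CP_2,\qquad u_f^{(1)}=\mathcal Cu_f^{(2)}\quad\text{for all admissible }f.$$
*In particular $g_1(t)=\Phi_t^*g_2(t)$. Moreover*
$$F_1(t,x,\rho)=F_2(t,\Phi_t(x),\rho)\quad\text{for }0\le\rho\le\rho_0(t,x):=\sup_f|u_f^{(1)}(t,x)|^2,$$
*and $\rho_0>0$ on $(0,T)\times M_1^\circ$.*

The conclusion is sharp. These transformations preserve $\Lambda$ when $\eta_2=\eta_1+\partial_\nu c$, and values of $F$ at unattained densities do not affect $\Lambda$. If $F$ is real analytic in $\rho$, as for $N=\beta|z|^2z$, it is determined completely.

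**Corollary 2 (moving Euclidean domains).** *Let $\Omega_1(t),\Omega_2(t)\subset\mathbb R^n$ be smoothly moving, bounded, connected, smooth domains. Suppose they share a stationary boundary patch $\Gamma$ and lie on the same side of it. Let $P_j=i\partial_t+(\nabla+iA_j)^2+V_j$ with $A_j$ real, and assume (1). If $\Lambda_1=\Lambda_2$, then $\Omega_1(t)=\Omega_2(t)$ for $0<t<T$, $F_1=F_2$ at attained densities, and*
$$A_2=A_1-ic^{-1}\nabla c,\qquad V_2=V_1+ic^{-1}\partial_tc$$
*for a smooth $c$ with $|c|=1$ and $c|_\Gamma=1$.*

**Corollary 3 (interior data).** *Allow $\partial M_j$ to be empty, assume (1), and let $\omega$ be a common nonempty open subset of $M_1^\circ$ and $M_2^\circ$. Suppose that for all small $S\in C_c^\infty((0,T]\times\omega)$ the solutions of $P_ju+N_j(u)=S$ with zero initial and boundary data agree on $(0,T)\times\omega$. Then there are $\Phi_t$ and $c$ as in Theorem 1, with $\Phi_t=\mathrm{id}$ and $c=1$ on $\omega$ in place of $\Gamma$, such that $P_1\mathcal C=\mathcal CP_2$. At each interior point, $F_1(t,x,\rho)=F_2(t,\Phi_t(x),\rho)$ for small $\rho$.*

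### 1.2 Earlier results

For time-independent coefficients, the geometry can be recovered by the boundary control method [BK]. That method does not allow general smooth time dependence. The best results we know for time-dependent coefficients are as follows.

- **Linear equation, known metric.** Eskin [E] recovered electromagnetic potentials in Euclidean domains. Kian and Tetlow [KT] treated simple manifolds.
- **Unknown time-dependent metric.** Jia [J] recovered $g(t)$ from the full linear scattering map. The metric must be a nontrapping, compactly supported perturbation of the Euclidean metric that admits a strictly convex function.
- **Nonlinear equation on manifolds.** Lassas, Oksanen, Sahoo, Salo and Tetlow [LOSST] recovered a potential and a nonlinear coefficient from data in a neighbourhood of the whole boundary. The metric is known, static, and subject to a condition on its geodesics. Mishra, Purohit and Sahoo [MPS] treat a fourth-order equation in a similar setting.
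- **Nonlinear equation, partial data.** Lai–Lu–Zhou [LLZ], Lai–Uhlmann–Yan [LUY], Kumar–Liu–Vashisth [KLV] and Arrepu–Zhou [AZ] observe on an arbitrary patch of a known Euclidean domain. They apply inputs on the whole boundary and assume that the coefficients are known near the whole boundary.

A one-patch theorem for the elliptic Calderón problem was recently announced in [O]. It concerns the stationary equation and is not used here.

In Theorem 1 the manifold and the time-dependent metric are unknown and unrestricted, both inputs and outputs are confined to $\Gamma$, and nothing is known near the boundary. To our knowledge it is new even for the potential of the Gross–Pitaevskii equation in a fixed Euclidean domain. We do need (1), which the cited papers do not assume. We make no claim about the linear equation or about stability.

### 1.3 Method

The key step of [KLV], also present in [LOSST], tests a higher-order linearization on waves with resonant momenta:
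$$\alpha_1+\alpha_2=\alpha_3,\qquad |\alpha_1|^2+|\alpha_2|^2=|\alpha_3|^2. \tag{3}$$
There, resonance isolates a coefficient. We use it in two other ways.

First, we iterate cubic resonances to carry a wave packet from $\Gamma$ to any point, in any direction, while all auxiliary packets stay in a prescribed region. Second, we linearize about an arbitrary solution $u_f$ and use (3) to read off $u_f$ at a point just outside the region already identified. Together these give a continuation argument across any sphere.

Using wave interactions as artificial sources is due to Kurylev, Lassas and Uhlmann [KLU]. Iterated resonant rectangles appear in the work of Colliander, Keel, Staffilani, Takaoka and Tao [CKSTT], and our saturation argument resembles the Agrachev–Sarychev method in control theory; see [S]. Identifying points by the values of solutions follows Lassas, Liimatainen and Salo [LLS].

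## 2. The forward problem

Let $\mathcal E$ be the space of smooth functions on $[0,T]\times M$ that vanish near $t=0$. Put
$$|w|_{k,t}=\sum_{j\le k}\|\partial_t^jw(t)\|_{H^{2k-2j}}.$$
Let $\bar P$ be $P$ with conjugated coefficients. We use operators
$$\mathbf L=\operatorname{diag}(P,\bar P)+B(t,x)$$
on pairs $w=(w^+,w^-)$, where $B$ is any smooth matrix.

**Lemma 4.**

*(a) For $S\in\mathcal E^2$ there is a unique $w\in\mathcal E^2$ with $\mathbf Lw=S$ and $w|_{\partial M}=0$. It satisfies $|w|_{k,t}\le C_k\int_0^t|S|_{k,t'}\,dt'$ for all $k\ge1$.*

*(b) For admissible $f$, problem (2) has a unique smooth solution. It depends smoothly on $f$ in the norm $\sup_t|\cdot|_{k_0,t}$, where $k_0>n/2+2$ may be fixed in advance. The same holds for small interior sources.*

*Proof.* (a) Multiply $w$ by $e^{-\lambda t}(dV_{g(t)}/dV_{g(0)})^{1/2}$ with $\lambda$ large. After renaming the source, the equation becomes $w'=A(t)w+S$ in $L^2$. Here $A(t)$ is a smooth family of isomorphisms $D=H^2\cap H_0^1\to L^2$, skew-adjoint up to uniformly bounded operators. For such a family and $S\in C^1([0,T];L^2)$, Kato's theorem [P, Ch. 5, Thms. 4.8 and 5.3] gives a unique solution in $C^1([0,T];L^2)\cap C([0,T];D)$ with $w(0)=0$.

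The family $A+A'A^{-1}$ is of the same type after another shift. If
$$v'=(A+A'A^{-1})v+S'-A'A^{-1}S,\qquad v(0)=0,$$
then $A^{-1}(v-S)$ has derivative $v$, and hence equals $w$. By induction $w\in C^\infty([0,T];D)$. Elliptic regularity then shows that $w$ is smooth.

The $L^2$ energy estimate for $\partial_t^kw$ and the elliptic estimates for $\partial_t^jw$, $j<k$, give
$$\|\partial_t^kw(t)\|_{L^2}\lesssim\int_0^t(|S|_{k,t'}+|w|_{k,t'})\,dt',$$
$$|w|_{k,t}\lesssim\|\partial_t^kw(t)\|_{L^2}+|S|_{k-1,t}+|w|_{k-1,t}.$$
Since $|\cdot|_{k-1,t}\le\int_0^t|\cdot|_{k,t'}\,dt'$ on $\mathcal E$, Gronwall's lemma proves the estimate.

(b) Give time derivatives weight two. In a product of derivatives of total weight at most $2k$, all factors but one have weight at most $k$. For $k\ge k_0$ these are bounded in $L^\infty$ by $C|u|_{k-1,t}$. Hence
$$|N(u)|_{k,t}\le C_k(|u|_{k-1,t})\,|u|_{k,t}.$$
Likewise, the completion of $\mathcal E$ in $\sup_t|\cdot|_{k_0,t}$ is an algebra on which $u\mapsto N(u)$ is smooth, with zero derivative at $0$.

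Extend $f$ into $M$ and use (a). Picard iteration converges for small data, and the implicit function theorem gives smooth dependence. The iterates lie in $\mathcal E$. By the last estimate, (a), and induction on $k$, they are bounded in every norm, so the limit is smooth. Uniqueness follows from the $L^2$ estimate. ∎

**Linearization.** Fix an admissible *background* $f$ and a finite set $I$ indexing pairs $(f_l^+,f_l^-)$ of functions in $C_c^\infty((0,T)\times\Gamma)$. Let $u$ solve (2) with data
$$f+\sum_{l\in I}\big(\varepsilon_lf_l^++\overline{\varepsilon_lf_l^-}\big),\qquad\varepsilon_l\in\mathbb C.$$
For nonempty $J\subset I$, let $\partial^J$ be the Wirtinger derivative $\prod_{l\in J}\partial_{\varepsilon_l}$ at $\varepsilon=0$. Put $\mathbf u_J=(u_J^+,u_J^-)=\partial^J(u,\bar u)$.

Let $\mathbf N^{(k)}$ be the $k$-th derivative of $(N,\bar N)$ with respect to $(z,\bar z)$ at $z=u_f$. With $B=\mathbf N^{(1)}$,
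$$\mathbf L\mathbf u_J=-\sum_{k\ge2}\ \sum_{\{J_1,\dots,J_k\}}\mathbf N^{(k)}[\mathbf u_{J_1},\dots,\mathbf u_{J_k}], \tag{4}$$
where the inner sum runs over partitions of $J$. The boundary value of $\mathbf u_J$ is $(f_l^+,f_l^-)$ if $J=\{l\}$, and zero otherwise. All $\mathbf u_J$ are smooth by Lemma 4(a).

## 3. Wave packets

Fix $t_0\in(0,T)$ and write $t=t_0+hs$, where $h\to0^+$ and $s$ ranges over a fixed interval $[-s_0,0]$. Pairs $(s,x)$ are called *events*. Geodesics and distances refer to $g(t_0)$. Extend $M$ and the coefficients to a closed manifold $\hat M$. Fix $r>0$ smaller than the injectivity radius of every $g(t)$, in both systems when there are two.

All families below have derivatives bounded by powers of $1/h$. A family is *negligible* if all its derivatives are $O(h^\infty)$, and $\equiv$ denotes equality modulo negligible families. A family is *concentrated* on a closed set if it is negligible outside every neighbourhood of that set. A product is concentrated on the intersection of the sets for its factors.

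By Lemma 4(a), if a family is negligible near $s=-s_0$ and solves a Dirichlet problem for $\mathbf L$ up to negligible errors, then it differs negligibly from the exact solution. So it suffices to construct approximate solutions.

### Particles

A *track* is a nonconstant geodesic $\gamma:[s_\gamma,0]\to M$ of length less than $r$ that lies in $M^\circ$ for $s>s_\gamma$. It is *born* at $(s_\gamma,\gamma(s_\gamma))$. A birth on $\partial M$ must be on $\Gamma$ and transversal.

We identify tracks with their graphs, so two tracks *meet* if they share an event. By the choice of $r$, tracks that meet with different velocities meet only once.

A *particle* is a track with a sign $\pm$. Its *frequency* is the covector
$$\zeta=\pm(-|\xi|^2,\xi),\qquad \xi=\tfrac12\dot\gamma^\flat.$$
A covector $(\sigma,\xi)$ is *characteristic* if $|\sigma|=|\xi|^2$.

### Spots

An *expansion* is a family $a_h\sim\sum_{k\ge0}h^{k/2}a_k$, asymptotic in the Schwartz topology. We call $a_0$ its *profile*. By Borel's lemma every sequence $(a_k)$ occurs. A *Gaussian* is a function $\kappa e^{-Q}$, where $\kappa\ne0$ and $Q$ is a complex quadratic form with positive definite real part.

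A *spot of order $m$* at a point $o$ is a family
$$\equiv h^m\chi\,e^{i\phi/h}a_h(\mathsf x/\sqrt h).$$
Here $\mathsf x$ are coordinates centred at $o$, $\chi$ is a cutoff equal to one near $o$, $\phi$ is real and smooth, and $a_h$ is an expansion. Its *frequency* is $d\phi(o)$ and its *phase* is $\phi(o)$.

Taylor's formula gives two rules.

- Replacing $\phi$ by a function with the same value and differential at $o$ multiplies the profile by $e^{iQ}$, with $Q$ a real quadratic form.
- Let $\Psi$ be an immersion into a Euclidean space with $\Psi(o)=0$. Let $b_h$ be an expansion on that space, possibly depending smoothly on $\mathsf x$. Then $\chi\, b_h(\Psi/\sqrt h)$ is a spot with profile $b_0|_{\mathsf x=0}\circ d\Psi(o)$. The remainders are controlled because $|\Psi|\asymp|\mathsf x|$.

In particular, being a spot and having a Gaussian profile do not depend on coordinates.

### Beams

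This is the standard propagation of coherent states [CR, Chs. 3–4]. Let $\gamma$ be a $+$ particle, prolonged slightly at both ends and contained in a chart. For a real constant $\theta$ put
$$\phi=\theta+|\xi|^2s+\xi(s)\cdot(x-\gamma(s)),\qquad y=(x-\gamma(s))/\sqrt h .$$
In the variables $(s,y)$, Taylor expansion of the coefficients gives
$$\begin{pmatrix}h&0\\0&h^2\end{pmatrix}e^{-i\phi/h}\,\mathbf L\,e^{i\phi/h}\sim\begin{pmatrix}i\partial_s-K(s)&0\\0&-2|\xi|^2\end{pmatrix}+\sum_{k\ge1}h^{k/2}R_k. \tag{5}$$
Indeed, in $e^{-i\phi/h}h^2Pe^{i\phi/h}$ the terms of order one cancel, and those of order $\sqrt h$ cancel by Hamilton's equations for $|\xi|_g^2$.

The operator $K(s)$ is the Weyl quantization of a real quadratic form, plus a complex function of $s$. It does not involve $B$. The $R_k$ are differential operators with coefficients polynomial in $y$. The propagator of $i\partial_s-K(s)$ is a nonzero multiple of a metaplectic operator, so it preserves Schwartz functions and Gaussians [CR, Ch. 3].

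Solving (5) order by order gives families
$$w=h^m\chi\,e^{i\phi/h}b_h(s,y),\qquad \mathbf Lw\equiv0,$$
where $b_h$ is an expansion depending smoothly on $s$ and $\chi=1$ near $\gamma$. We call them *beams of order $m$*. The profile is $(b,0)$, where $b$ may be prescribed at one time and then evolves linearly and independently of $B$. A Gaussian beam has size $\asymp h^m$ along $\gamma$. Beams on $-$ particles are obtained by conjugating and exchanging the components.

Suppose two particles meet with different velocities. Then $(x-\gamma_1(s),x-\gamma_2(s))$ is an immersion near the meeting event. By the second rule, the product of their beams is a spot there. Orders, phases and frequencies add, and Gaussian profiles give a Gaussian profile. The same holds for the product of a beam and a spot lying on its track.

**Lemma 5.** *Let $S$ be a spot of order $m$ and frequency $\zeta$ at an interior event $(s_*,x_*)$.*

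*(a) If $\zeta$ is not characteristic, then $\mathbf Lw\equiv S$ is solved by a spot of order $m+2$ with the same frequency and phase.*

*(b) Suppose $\zeta$ is the frequency of a $\pm$ particle born at this event, where $s_*=0$ is allowed. Let $\Theta$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Then $\mathbf Lw\equiv S$ is solved by*
$$w=\Theta\big((s-s_*)/\sqrt h\big)\,w_0+w_1,$$
*with a beam $w_0$ and a spot $w_1$ of order $m+\frac32$. Their profiles are independent of $B$ and are linear functions of the $\pm$ component of the profile of $S$. If that component is Gaussian, so is the beam.*

*Proof.* (a) On spots of frequency $(\sigma,\xi)$, the operator $h^2\mathbf L$ multiplies the profile by the invertible matrix $\operatorname{diag}(-\sigma-|\xi|^2,\ \sigma-|\xi|^2)$. Solve order by order.

(b) Take the sign $+$. Write $S$ with the function $\phi$ above and the variables $\tau=(s-s_*)/\sqrt h$ and $y$. Let its profile be $(S^+,S^-)$. The functions
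$$b=-i\int_{\mathbb R}S^+d\tau,\qquad a^+=\int_{-\infty}^\tau(-iS^+-\Theta'b)\,d\tau',\qquad a^-=-\frac{S^-}{2|\xi|^2}$$
are Schwartz. Take a beam $w_0$ of order $m+\frac32$ with profile $(b,0)$ at $s_*$, and
$$w_1=\chi e^{i\phi/h}\big(h^{m+3/2}a^+,\ h^{m+2}a^-\big).$$
By (5), $\mathbf Lw-S$ is a spot of order $m+\frac12$. Iterate and sum asymptotically. Finally, integrating a Gaussian in one variable gives a Gaussian. ∎

Let $\gamma$ be a $\pm$ particle born on $\Gamma$. *Gaussian data* for $\gamma$ is a spot of order zero on $\mathbb R\times\Gamma$, supported close to the birth event, whose frequency is the tangential part of $\zeta$. Its $\pm$ component has Gaussian profile and its other component vanishes.

**Lemma 6.** *The solution of $\mathbf Lw=0$ with Gaussian data is concentrated on $\gamma$. After the birth it is, modulo negligible terms, a Gaussian beam of order zero with profile independent of $B$. At the birth event, $h\partial_\nu w^\pm/w^\pm\to\pm i\xi(\nu)$.*

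*The same holds backwards in time, for a geodesic that ends transversally on $\Gamma$.*

*Proof.* Take the sign $+$. By transversality, $x-\gamma(s)$ restricts to a coordinate system on $\mathbb R\times\partial M$. So the trace of a beam is a boundary spot. Every profile $(a,0)$ arises in this way, and Gaussians correspond to Gaussians. We cut the beam off in time where the prolonged geodesic is outside $M$.

To obtain profiles $(0,a)$ we use a boundary layer. Take coordinates $(x',x_n)$, centred and orthonormal at the birth point, with $M=\{x_n\ge0\}$. Use the phase function $\phi|_{x_n=0}$ and the variables
$$\tau=(s-s_\gamma)/\sqrt h,\qquad y'=x'/\sqrt h,\qquad \varrho=x_n/h.$$
Then $h^2\mathbf L$ expands in powers of $\sqrt h$ with polynomial coefficients. Its leading term is
$$\operatorname{diag}(\partial_\varrho^2+\xi_n^2,\ \partial_\varrho^2-\mu^2),\qquad \mu=(|\xi|^2+|\xi'|^2)^{1/2}.$$
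Consider functions equal to $e^{-\mu\varrho}$ times a polynomial in $\varrho$ with Schwartz coefficients in $(\tau,y')$. Every term of the expansion preserves this class, and the leading term is surjective on it. Starting from $(0,a\,e^{-\mu\varrho})$, we obtain an approximate solution concentrated at the birth event, whose trace has profile $(0,a)$.

Now correct the trace order by order with beams and layers. For Gaussian data the layers first appear at order $\frac12$, so the limit is that of the beam. The construction is symmetric in time. ∎

## 4. Cascades

Let $\gamma$ be a particle born in $M^\circ$ with velocity $v$. Particles $\gamma_1,\gamma_2,\gamma_3$ are *parents* of $\gamma$ if the following hold.

- They are born before $\gamma$ and pass through its birth event.
- $\gamma_1$ and $\gamma_3$ have the sign of $\gamma$, and $\gamma_2$ has the opposite sign.
- For some nonzero $a\perp b$, their velocities at that event are
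$$v_1=v+a,\qquad v_2=v+a+b,\qquad v_3=v+b,$$
and
$$v\cdot v_2\ne0,\qquad (v_j-v)\cdot v\ne0,\qquad (v_j-v)\cdot v_j\ne0\quad(j=1,3). \tag{6}$$

The rectangle condition says that $\zeta_1+\zeta_2+\zeta_3=\zeta$. Expanding squares shows that (6) says that no sum of two of $\zeta_1,\zeta_2,\zeta_3$ is characteristic.

A *cascade* is a finite family tree consisting of a particle, the *root*, and its ancestors. Each member either has three parents or is a *leaf* born on $\Gamma$. Two members are *unrelated* if neither is an ancestor of the other. We require that unrelated members meet only if they are parents of the same member.

### Existence

Let $W\subset M$ be open with $\emptyset\ne W\cap\partial M\subset\Gamma$. Let $U\subset M^\circ$ be a connected open set containing $W\cap M^\circ$. Put
$$d_U(x)=\min\{r,\operatorname{dist}(x,\hat M\setminus U)\}.$$

**Proposition 7.** *Let $\gamma$ be a particle born at a point $x\in U$, of length less than $\sqrt2\,d_U(x)$. Let $\mathcal Z$ be a countable union of graphs of smooth curves $s\mapsto y(s)$ that does not contain the birth event of $\gamma$. Then $\gamma$ is the root of a cascade whose other members avoid $\mathcal Z$ and lie in $U$, apart from the birth points of the leaves.*

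The root may leave $U$. This is what permits continuation later.

*Proof.* A *state* is a triple $(s,x,v)$ with $s<0$, $x\in U$ and $0\ne v\in T_xM$. Let $\mathcal A$ be the open set of initial states of tracks contained in $U$.

For a set $\mathcal S$ of states, let $\square\mathcal S$ consist of the states $(s,x,v)$ such that
$$(s,x,v+a),\ (s,x,v+b),\ (s,x,v+a+b)\in\mathcal S$$
for some nonzero $a\perp b$. Working in a local orthonormal frame shows that $\square\mathcal S$ is open if $\mathcal S$ is.

Let $\mathcal R_0$ consist of the states occupied, after birth, by tracks born on $W\cap\partial M$ and otherwise contained in $U$. Let $\mathcal R_{k+1}$ consist of $\mathcal R_k$ and the states occupied, after birth, by tracks with initial state in $\mathcal A\cap\square\mathcal R_k$.

These sets are open. They are invariant under the forward geodesic flow and under $(s,x,v)\mapsto(\lambda s,x,v/\lambda)$, $\lambda>0$. Put $\mathcal R=\bigcup_k\mathcal R_k$. A state in the open set $\mathcal A\cap\square\mathcal R_k$ stays in it when flowed slightly backwards. Hence
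$$\mathcal A\cap\square\mathcal R\subset\mathcal R. \tag{7}$$

*Step 1: all short states belong to $\mathcal R$.* Let
$$E_x=\{w\in T_xM:0<|w|<d_U(x)\},\qquad O_x=\{w\in E_x:(-1,x,w)\in\mathcal R\}.$$
We claim that $O_x=E_x$ for all $x\in U$.

Suppose $\emptyset\ne O_x\ne E_x$. Since $E_x$ is connected, some open ball $D\subset O_x$ has a boundary point $w\in E_x\setminus O_x$. Let $e_1$ be the inward unit normal of $D$ at $w$, and let $e_2\perp e_1$ be a unit vector. Take $a=\epsilon(e_1+e_2)$ and $b=\epsilon(e_1-e_2)$ with $\epsilon>0$ small. Then $w+a$, $w+b$ and $w+a+b$ lie in $D$. By (7), $w\in O_x$, a contradiction. So each $O_x$ is empty or equals $E_x$.

The set $U'=\{x:O_x\ne\emptyset\}$ is open. It is nonempty: follow a short normal track from $W\cap\partial M$ until $s$ is close to $0$, and rescale.

It is also closed in $U$. Let $y\in U'$ and $0<d=\operatorname{dist}(x,y)<d_U(x)/4$. The short geodesic at $y$ when $s=-1$ and at $x$ when $s=-\frac12$ has speed $2d<d_U(y)$. Its state at $s=-1$ is therefore in $\mathcal R$, and so is its state at $s=-\frac12$. Rescaling gives an element of $O_x$ of length $d$. Hence $U'=U$.

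*Step 2: the root.* Let $w=|s_\gamma|\dot\gamma(s_\gamma)$, so that $|w|<\sqrt2\,d_U(x)$. Take a square with opposite vertices $w$ and $\epsilon w$. Its other two vertices have squared length $(1+\epsilon^2)|w|^2/2$. For small $\epsilon>0$, all vertices other than $w$ lie in $E_x$. Thus the initial state of $\gamma$ lies in some $\square\mathcal R_k$.

*Step 3: avoiding unwanted meetings.* We build the tree backwards from the root. We maintain that each particle awaiting parents has initial state in some $\square\mathcal R_k$, and that its birth event lies neither in $\mathcal Z$ nor on another chosen track.

Take such a particle, with initial state $(s_*,x_*,v)\in\square\mathcal R_k$. The permitted pairs $(a,b)$ form a nonempty open subset of the manifold $\{a\perp b,\ a,b\ne0\}$. On this manifold the maps $a$, $b$ and $a+b$ are submersions. Indeed, the linearized constraint $b\cdot\dot a+a\cdot\dot b=0$ can be solved with any one of $\dot a$, $\dot b$, $\dot a+\dot b$ prescribed.

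Let $y(s)$ be one of the curves of $\mathcal Z$ or another chosen track. It does not pass through $(s_*,x_*)$. A track through this event can therefore meet it only if its velocity there lies on the curve
$$s\mapsto\frac{\exp_{x_*}^{-1}y(s)}{s-s_*},\qquad s\ne s_*,\quad \operatorname{dist}(x_*,y(s))<r.$$
Since $n\ge2$, these velocities form a null set. So do the velocities excluded by (6). Choose $(a,b)$ so that $v_1,v_2,v_3$ avoid them.

Each state $(s_*,x_*,v_j)\in\mathcal R_k$ is occupied by a track born earlier, either on $W\cap\partial M$ or with initial state in $\mathcal A\cap\square\mathcal R_{k-1}$. Add these tracks with the required signs. They avoid $\mathcal Z$, and they meet only one another and their child, at $(s_*,x_*)$. So the maintained property persists. The index $k$ drops in each generation, so the process ends. ∎

### The waves of a cascade

We have
$$N_{z\bar z}=(2F_\rho+\rho F_{\rho\rho})z=2\beta z+O(|z|^3),\qquad N_{zz\bar z}=2\beta+O(|z|^2).$$
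Take $\delta$ so small that all $u_f$ have values in an open disc on which, for every $(t,x)$, $N_{zz\bar z}\ne0$ and $z\mapsto N_{z\bar z}$ is a diffeomorphism onto its image.

Let $I$ be the set of leaves of a cascade. Give each leaf Gaussian data $(f_l^+,f_l^-)$ supported in $s<0$. For a member $\gamma$, let $I_\gamma$ be the set of leaves among $\gamma$ and its ancestors. Define $A_\gamma(f)\ne0$ as the product of
$$\frac{N_{zz\bar z}(t_0,x,u_f(t_0,x))}{2\beta(t_0,x)}$$
over the birth points $x$ of the non-leaves among $\gamma$ and its ancestors, conjugating the factors that belong to $-$ particles.

**Proposition 8.** *For every admissible background $f$:*

1. *$\mathbf u_{I_\gamma}$ is concentrated on $\gamma$ and is a beam after the birth, modulo negligible terms. Its order depends only on the tree, and its phase is independent of $f$. Its profile is $A_\gamma(f)$ times a Gaussian independent of $f$.*
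2. *If $\gamma,\gamma'$ are parents of the same member, then $\mathbf u_{I_\gamma\cup I_{\gamma'}}$ is a spot at their meeting event.*
3. *All other $\mathbf u_J$ are negligible.*

*Proof.* Use induction on $|J|$. Lemma 6 covers single leaves.

By the inductive hypothesis, a non-negligible term in (4) gives at least two members that pass through one event and whose leaf sets partition $J$. Members with disjoint leaf sets are unrelated. So these are two or three parents of one member. This proves 3.

For two parents of orders $m_1,m_2$, the source is a spot with noncharacteristic frequency. Lemma 5(a) gives 2, with order $m_1+m_2+2$.

For three parents, the source is a spot with the frequency of the child. The term $\mathbf N^{(3)}$ has order $m_1+m_2+m_3$, and the three terms $\mathbf N^{(2)}$ are two orders higher. For a $+$ child, the parents have profiles $(b_1,0)$, $(0,b_2)$, $(b_3,0)$. The $+$ component of the profile of the source is therefore the Gaussian $-N_{zz\bar z}\,b_1b_2b_3$. For a $-$ child the coefficient is conjugated. Lemma 5(b) gives 1. ∎

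The same argument shows that all products over nontrivial partitions of $I$ are concentrated at the birth of the root. So for any smooth $H(t,x,z)$, the chain rule gives
$$\partial^I[H(t,x,u)]\equiv H_z(t,x,u_f)\,u_I^++H_{\bar z}(t,x,u_f)\,u_I^-\qquad\text{near }s=0. \tag{8}$$

By Proposition 7 with $U=M^\circ$, a root of either sign can arrive at any $p\in M^\circ$ at $s=0$ with any $\xi\ne0$. One only has to take $|s_\gamma|$ small. We call this a *cascade aimed at $(p,\xi)$*.

## 5. Matching points

The quantity that we shall measure in the interior is
$$Y_f(t,x)=N_{z\bar z}(t,x,u_f(t,x)).$$

**Lemma 9.** *Let $t_0\in(0,T)$ and $p\in M^\circ$.*

*(a) Some admissible $f$ that vanishes at $t=t_0$ has $u_f(t_0,p)\ne0$, and hence $Y_f(t_0,p)\ne0$.*

*(b) If $\tilde p\ne p$, then $f\mapsto Y_f(t_0,p)$ is not a constant multiple of $f\mapsto Y_f(t_0,\tilde p)$. The same holds for $u_f$.*

*(c) There are functions $w_0,\dots,w_n$, each a constant multiple of some $\partial^IY$, such that $w_k(t_0,p)=1$ and the functions $\operatorname{Im}(w_k/w_0)(t_0,\cdot)$, $1\le k\le n$, are coordinates near $p$.*

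*Proof.* Use the background $0$ and a $+$ cascade aimed at $(p,\xi)$. By (8), $w=\partial^IY\equiv2\beta u_I^+$ near $s=0$. Hence
$$|w(t_0,p)|\asymp h^m,\qquad w(t_0,\tilde p)=O(h^\infty),\qquad h\,\frac{d_xw}{w}(t_0,p)\to i\xi.$$
The same is true of $u_I^+$. This proves (a) and (b). For (c), take nonzero $\xi_0,\dots,\xi_n$ such that the $\xi_k-\xi_0$ form a basis. Fix $h$ small and normalize. ∎

Now consider two systems. A point $(t,p)\in(0,T)\times M_1^\circ$ is *matched* to $p'\in M_2^\circ$ if there is a constant $\kappa$ with
$$Y_f^{(1)}(t,p)=\kappa\,Y_f^{(2)}(t,p')\qquad\text{for all admissible }f. \tag{9}$$
By Lemma 9, $\kappa\ne0$, both $\kappa$ and $p'=:\Phi_t(p)$ are unique, and $\Phi_t$ is injective.

Let $\mathcal G$ be the open set of points that have a neighbourhood whose points are all matched into one compact subset of $M_2^\circ$. Write $\mathcal G_t$ for its time slices.

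**Proposition 10.** *On $\mathcal G$ the map $\Phi$ is smooth and $g_1(t)=\Phi_t^*g_2(t)$. There is a smooth nonvanishing $c$ on $\mathcal G$ such that*
$$u_f^{(1)}=\mathcal Cu_f^{(2)},\qquad P_1\mathcal C=\mathcal CP_2,$$
$$N_1(t,x,z)=c\,N_2(t,\Phi_t(x),z/c)\quad\text{for }|z|^2\le\rho_0(t,x), \tag{10}$$
$$2c^{-1}\nabla c=i\big(\Phi_t^*X_2-X_1-(d\Phi_t)^{-1}\partial_t\Phi_t\big). \tag{11}$$
*In particular $|c|$ is locally constant in $x$.*

*Proof.* *Smoothness.* Let $(t_k,p_k)\to(t,p)$ in $\mathcal G$. Any subsequence of $\Phi_{t_k}(p_k)$ has a further subsequence converging to some $p''\in M_2^\circ$. Choosing $f$ with $Y_f^{(2)}(t,p'')\ne0$ shows that the constants $\kappa_k$ converge along it. So $(t,p)$ is matched to $p''$, and $\Phi$ is continuous.

Identity (9) passes to the derivatives $\partial^IY$, and $\kappa$ cancels in their ratios. Lemma 9(c) for the second system shows that $\Phi$ is smooth in $(t,x)$. Lemma 9(c) for the first shows that $d\Phi_t$ is invertible. Then $\kappa$ is smooth by (9).

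*The relation between the solutions is linear.* Write $u_f=u_f^{(1)}$ and $\tilde u_f=u_f^{(2)}\circ\Phi$. Inverting $z\mapsto N_{2,z\bar z}$ in (9) gives $\tilde u_f=\psi(t,x,u_f)$. The function $\psi$ is smooth near all attained values and commutes with rotations of $z$. Pulling back the second equation gives
$$\tilde P\,[\psi(t,x,u_f)]+\tilde N(t,x,\psi(t,x,u_f))=0,$$
where $\tilde P=i\partial_t+\Delta_{\tilde g}+(\text{first order in }x)$ and $\tilde g=\Phi_t^*g_2$.

Fix $(t_0,p)\in\mathcal G$ and a background $f$. Apply $\partial^I$ for a $-$ cascade of the first system aimed at $(p,\xi)$. Its root has frequency $(|\xi|^2_{g_1},-\xi)$ and profile $(0,b)$ with $b$ Gaussian. By (8), the term of order $h^{m-2}$ at $(t_0,p)$ gives
$$\big(|\xi|_{g_1}^2+|\xi|_{\tilde g}^2\big)\,\psi_{\bar z}(t_0,p,u_f(t_0,p))=0 .$$

The attained values $u_f(t_0,p)$ form a disc of positive radius. This follows from Lemma 9(a), the continuity of $\lambda\mapsto u_{\lambda f}$, and the identity $u_{e^{i\theta}f}=e^{i\theta}u_f$. On this disc $\psi(t_0,p,\cdot)$ is holomorphic and commutes with rotations, so it is linear. Its slope at $0$ is $1/c$, where $c=\kappa\,(\beta_2\circ\Phi)/\beta_1$. Thus $u_f^{(1)}=\mathcal Cu_f^{(2)}$.

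*The equations agree.* The operator $R=P_1-\mathcal CP_2\mathcal C^{-1}$ involves only $x$-derivatives. Every $u_f$ satisfies $Ru_f+H(t,x,u_f)=0$, where $H=O(|z|^3)$ is the difference of the two sides of (10).

Use the background $0$ and a $+$ cascade aimed at $(p,\xi)$. By (8), $Ru_I^+(t_0,p)=O(h^\infty)$. On the other hand, $(hD_x)^\alpha u_I^+/u_I^+\to\xi^\alpha$ at this point. Since $\xi\ne0$ is arbitrary, the coefficients of $R$ of orders two, one and zero vanish successively at $(t_0,p)$.

So $R=0$, and $H(t,x,u_f)=0$, which is (10). The second-order part of $P_1\mathcal C=\mathcal CP_2$ gives $g_1=\Phi_t^*g_2$, and the first-order part gives (11). The right side of (11) is purely imaginary, so $\nabla|c|=0$. ∎

## 6. Every point is matched

Assume from now on that $\Lambda_1=\Lambda_2$.

### The boundary metrics agree

Fix $t_0$, a covector $\xi'\in T^*\Gamma$, and $E>\max_j|\xi'|^2_{g_j}$. Take Gaussian data of frequency $(-E,\xi')$, centred at a time $s<0$ close to $0$. They launch a $+$ particle in each system. Lemma 6 and the first linearization of $\Lambda$ give
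$$E-|\xi'|_{g_1}^2=E-|\xi'|_{g_2}^2.$$
Hence $g_1(t)=g_2(t)$ on $T\Gamma$.

A geodesic that starts or ends transversally on $\Gamma$ in $M_1$ therefore has a *twin* in $M_2$, with the same boundary event, speed and tangential velocity. Twins have the same Gaussian data.

### The probe

Consider two cascades in one system, with a $+$ root $\gamma_1$ and a $-$ root $\gamma_2$. Either may be a single leaf. Suppose that members of different cascades do not meet, except that the roots may meet once, after both births and with different velocities.

Let $I$ be the set of all leaves. The induction of Proposition 8 shows that $\mathbf u_J$ is negligible if $J\ne I$ contains leaves of both cascades. It also gives
$$\mathbf L\mathbf u_I\equiv S:=-\mathbf N^{(2)}[\mathbf u_{I_{\gamma_1}},\mathbf u_{I_{\gamma_2}}].$$
If the roots do not meet, $S$ is negligible. If they meet at $(s_*,x_*)$, then $S$ is a spot of frequency $\zeta_1+\zeta_2$, whose order $m$ depends only on the trees. The $+$ component of its profile is
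$$A(f)\,Y_f(t_0,x_*)\,G,\qquad A=A_{\gamma_1}A_{\gamma_2}, \tag{12}$$
where $G$ is a Gaussian independent of $f$.

In the first system we shall make the roots meet at a chosen point $p$, with velocities satisfying the resonance (3):
$$v_1=v_0+v_2,\qquad v_0\perp v_2,\qquad v_0\ne0. \tag{13}$$
Then $\zeta_1+\zeta_2$ is the frequency of a $+$ particle with velocity $v_0$.

In both lemmas below, comparing the two systems will give
$$e^{i\theta_1/h}\kappa_1Y_f^{(1)}(t_0,p)=e^{i\theta_2/h}\kappa_2Y_f^{(2)}(t_0,p')+o(1)\quad\text{for each admissible }f. \tag{14}$$
Here $\kappa_1\ne0$, and $\theta_j,\kappa_j,p'$ are independent of $f$ and $h$. The point $p'$ is where the roots meet in the second system. If they do not meet, the term containing $\kappa_2$ is absent.

Let $h\to0$ along a sequence on which the two exponentials agree. By Lemma 9(a), the term containing $\kappa_2$ must be present and nonzero. So (14) implies that $(t_0,p)$ is matched to $p'$.

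**Lemma 11.** *Every point of $(0,T)\times\Gamma$ has a neighbourhood whose interior points lie in $\mathcal G$.*

*Proof.* Let $(t_0,p)$ be an interior point near the given point, and let $d=\operatorname{dist}(p,\partial M_1)$. Let $e_1$ be the gradient of this distance at $p$, and let $e_2\perp e_1$ be a unit vector. The vectors
$$v_1=d(e_1+3e_2),\qquad v_2=d(2e_1+2e_2),\qquad v_0=d(-e_1+e_2)$$
satisfy (13). Let $\gamma_k$ be the geodesic through $p$ at $s=-2$ with velocity $v_k$.

After scaling lengths by $1/d$, both manifolds converge smoothly near the given boundary point to a half-space as $d\to0$, locally uniformly in $t_0$. So for small $d$, $\gamma_1$ and $\gamma_2$ are tracks born on $\Gamma$ at times close to $-3$ and $-\frac52$. The geodesic $\gamma_0$ lies in $M_1^\circ$ from $s=-4$ until it exits transversally through $\Gamma$ at a time close to $-1$.

The same statements hold for the twins $\gamma_k'$. From the birth of $\gamma_2'$ onwards, $\gamma_1'$ has distance at least $d/3$ from $\partial M_2$. Thus $\gamma_1'$ and $\gamma_2'$ meet at most once, and any meeting point $p'$ has distance at least $d/3$ from $\partial M_2$.

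Apply the probe to the two leaves $\gamma_1,\gamma_2$ and to their twins, with the same data. Here $m=0$ and $A=1$.

The formal adjoint $\mathbf L^*$ with respect to $dV_{g(t)}dt$ has the same form as $\mathbf L$, with another matrix $B$. By Lemma 6, each system has a backward solution $\mathbf L^*\mathbf v\equiv0$ along $\gamma_0$, respectively $\gamma_0'$, with the same $+$ Gaussian data. Green's formula on $-4\le s\le0$ gives
$$\iint_M\langle S,\mathbf v\rangle\,dV\,dt=\iint_\Gamma\langle\partial_\nu\mathbf u_I,\mathbf v\rangle\,dV_{\partial M}\,dt+O(h^\infty).$$
The right side is the same for the two systems up to $O(h^\infty)$, since $\partial_\nu\mathbf u_I$ is a second derivative of $(\Lambda,\bar\Lambda)$ at $f$.

The integrand on the left is negligible or is a spot of frequency $\zeta_1+\zeta_2-\zeta_0$. A spot of nonzero frequency has integral $O(h^\infty)$. For frequency zero, (12) shows that the integral is
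$$h^{(n+3)/2}e^{i\theta/h}\big(\kappa\,Y_f(t_0,x_*)+o(1)\big),$$
where $\kappa\ne0$ is the integral of a Gaussian independent of $f$. The frequency is zero in the first system. This proves (14). The bound $\operatorname{dist}(p',\partial M_2)\ge d/3$ gives the local compactness required in the definition of $\mathcal G$. ∎

**Lemma 12.** $\mathcal G=(0,T)\times M_1^\circ$.

*Proof.* Fix $t_*\in(0,T)$. By Lemma 11 there is a coordinate half-ball $W$ centred on $\Gamma$, with $W\cap\partial M_1\subset\Gamma$, such that $W\cap M_1^\circ\subset\mathcal G_t$ for $t$ near $t_*$. Let $U_t$ be the component of $\mathcal G_t$ that contains $W\cap M_1^\circ$.

Suppose $U_{t_*}\ne M_1^\circ$. Since $M_1^\circ$ is connected, some small geodesic ball $D=B(o,R)\subset U_{t_*}$ has a boundary point $p_*\in M_1^\circ\setminus U_{t_*}$. We show that $(t_*,p_*)\in\mathcal G$. This is a contradiction, because $U_{t_*}$ is a component of the open set $\mathcal G_{t_*}$.

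*Step 1: the image stays away from $\partial M_2$.* The image under $\Phi_{t_*}$ of the radius from $o$ to $p_*$ has finite length, so it converges to some $p_*'\in M_2$. Choose $f$ as in Lemma 9(a) at $(t_*,p_*)$. Since $|c|$ is constant along the radius, Proposition 10 gives $u_f^{(2)}(t_*,p_*')\ne0$. But $u_f^{(2)}(t_*,\cdot)$ vanishes on $\partial M_2$. Hence $p_*'\in M_2^\circ$.

Moving $o$ along the radius and shrinking $D$, we may assume
$$10R<\min\{r,\ \operatorname{dist}(p_*,\partial M_1),\ \operatorname{dist}(p_*',\partial M_2)\}.$$
Note that $\Phi_{t_*}(D)\subset B(p_*',2R)$.

*Step 2: a collision that sends a wave back into $D$.* Let $e_1$ be the outward unit normal of $D$ at $p_*$, and let $e_2\perp e_1$ be a unit vector. Put
$$v_2=R(e_1+\alpha e_2),\qquad v_0=\epsilon(e_2-\alpha e_1),\qquad v_1=v_0+v_2 .$$
These satisfy (13). Let $\gamma_k$ pass through $p_*$ at $s=-\frac14$ with velocity $v_k$. Take $\gamma_1,\gamma_2$ on $[-\frac54,0]$ and $\gamma_0$ on $[-\frac14,0]$.

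Choose $\alpha>0$ small, and then $\epsilon>0$ small. Then:

- $\gamma_1$ and $\gamma_2$ have lengths less than $1.3R$;
- they are born at distinct points within $R/50$ of $o$;
- $|v_0|<R$, and $x_0=\gamma_0(0)$ lies in $D$, because $v_0$ points strictly into $D$.

Let $D'\Subset D$ be a concentric ball of radius greater than $0.98R$ that contains $x_0$.

Now take any $(t_0,p)$ close to $(t_*,p_*)$. Repeat the construction at $p$, using $g_1(t_0)$ and a nearby orthonormal pair. The strict inequalities persist, and $x_0\in D'$. The union of $\overline{D'}$ and a path in $U_{t_*}$ joining it to $W$ is compact and connected, so $\overline{D'}\subset U:=U_{t_0}$. Since $1.3<0.95\sqrt2$, Proposition 7 applies to $\gamma_1$ and $\gamma_2$ in $U$.

*Step 3: the same cascades operate in both systems.* Write $\Phi=\Phi_{t_0}|_U$. Let $\gamma_1',\gamma_2'$ be the geodesics in $M_2$ on $[-\frac54,0]$ whose initial states are the images of those of $\gamma_1,\gamma_2$. They remain in $B(p_*',4R)$, so they are tracks. They start at distinct points, so they meet at most once, after their births.

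Construct a cascade with $+$ root $\gamma_1$, taking
$$\mathcal Z=\gamma_2\cup\{(s,x):x\in U,\ \Phi(x)=\gamma_2'(s)\}.$$
This is a countable union of graphs of smooth curves, because $\Phi$ is a diffeomorphism onto an open set. Next construct a cascade with $-$ root $\gamma_2$, taking for $\mathcal Z$ the whole first cascade and the corresponding preimage of $\gamma_1'$. In each case the birth event of the root is outside $\mathcal Z$. The two cascades form a probe in $M_1$.

We claim that $\Phi$ maps each leaf $\gamma$ to its twin. Apply Lemma 6 in the second system on a short time interval after the birth; the choice of final time plays no role in that lemma. The first-order wave there is concentrated on the twin. The first-order wave of the first system is not negligible at any event of $\gamma$. By Proposition 10 the two waves correspond under $\Phi_{t_0+hs}$, which tends to $\Phi$. So $\Phi\circ\gamma$ and the twin agree for a short time. Both are geodesics, so they agree throughout.

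The map $\Phi$ is an injective local isometry. Hence the images of the non-root members, together with $\gamma_1'$ and $\gamma_2'$, form two cascades in $M_2$ with the same boundary data. By the choices of $\mathcal Z$ they form a probe.

All collisions within the cascades occur in $U$. There, (10) shows that $N_{zz\bar z}$ and $\beta$ in the two systems differ by the same factor $|c|^{-2}$. Thus $A(f)$ is the same in both systems, as is the order $m$.

*Step 4: comparison.* In the first system, (12), (13) and Lemma 5(b) give a beam along $\gamma_0$. Therefore
$$u_I^{(1),+}(t_0,x_0)=h^{m+3/2}e^{i\theta_1/h}\big(\kappa_1A(f)Y_f^{(1)}(t_0,p)+o(1)\big),\qquad\kappa_1\ne0.$$

In the second system, $u_I^{(2),+}=O(h^{m+2})$ if the roots do not meet, or if they meet with noncharacteristic total frequency. Suppose they meet at $p'$ with characteristic frequency. Its time component is $-|v_0|^2/4$, as in the first system. So it is the frequency of a $+$ particle of speed $|v_0|<R$, which stays in $B(p_*',6R)\subset M_2^\circ$. By (12) and the linearity in Lemma 5(b),
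$$u_I^{(2),+}(t_0,\Phi(x_0))=h^{m+3/2}e^{i\theta_2/h}\big(\kappa_2'A(f)Y_f^{(2)}(t_0,p')+o(1)\big),$$
with some $\kappa_2'\in\mathbb C$ independent of $f$.

Since $x_0\in U$, Proposition 10 gives
$$u_I^{(1),+}(t_0,x_0)=c(t_0,x_0)\,u_I^{(2),+}(t_0,\Phi(x_0)).$$
Dividing by $h^{m+3/2}A(f)$ yields (14). So every $(t_0,p)$ near $(t_*,p_*)$ is matched into the compact set $\overline{B(p_*',4R)}\subset M_2^\circ$. Hence $(t_*,p_*)\in\mathcal G$. ∎

## 7. Proofs of the main results

*Proof of Theorem 1.* By Lemma 12, every point of $(0,T)\times M_1^\circ$ is matched. Exchanging the systems shows that $\Phi_t:M_1^\circ\to M_2^\circ$ is onto. By Proposition 10 it is an isometry depending smoothly on $t$.

We extend it to the boundary. Fix $t_*$ and $y\in\partial M_1$, and take $o$ on the inward normal geodesic close to $y$. For $(t,x)$ near $(t_*,y)$ with $x\in M_1^\circ$, the short geodesic from $o$ to $x$ lies in $M_1^\circ$, by transversality. Therefore
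$$\Phi_t(x)=\exp^{g_2(t)}_{\Phi_t(o)}\Big(d\Phi_t(o)\,\big(\exp_o^{g_1(t)}\big)^{-1}x\Big).$$
The right side is smooth in $(t,x)$ up to the boundary. The same applies to $\Phi_t^{-1}$. So $\Phi_t$ extends to a smooth family of diffeomorphisms $M_1\to M_2$. Integrating (11) along the same geodesics extends $c$ smoothly and without zeros.

On $\Gamma$, the identity $u_f^{(1)}=\mathcal Cu_f^{(2)}$ reads $f(t,x)=c(t,x)f(t,\Phi_t(x))$ for all admissible $f$. Hence $\Phi_t(x)=x$ and $c=1$ there. Since $|c|$ is constant in $x$, we get $|c|=1$ everywhere. Now (10) is the assertion about $F$, and $\rho_0>0$ by Lemma 9(a). ∎

*Proof of Corollary 2.* Pull the equations back to fixed domains by diffeomorphisms that are stationary on $\Gamma$. The motion only adds a real vector field to $X$, so Theorem 1 applies. It gives a Euclidean isometry from $\overline{\Omega_1(t)}$ to $\overline{\Omega_2(t)}$. This is the restriction of a rigid motion that fixes $\Gamma$ and its inward normal, so it is the identity. The formulas for $A_2$ and $V_2$ follow from $P_2=c^{-1}P_1c$. ∎

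*Proof of Corollary 3.* For small $w\in C_c^\infty((0,T]\times\omega)$, the source $P_1w+N_1(w)$ produces the solution $w$ in the first system. By hypothesis, $P_2w+N_2(w)=P_1w+N_1(w)$. Scaling $w$ shows that $P_1=P_2$ on $\omega$, and then that $F_1=F_2$ there for small $\rho$.

Remove an open coordinate ball $D\Subset\omega$. The manifolds $M_j\setminus D$ are connected because $n\ge2$. Take $\Gamma=\partial D$ and $\eta=0$.

For $f$ small in a sufficiently high norm, extend $u_f^{(1)}$ into $D$ by a linear extension operator bounded in every Sobolev norm. The extension solves the first equation with a small source supported in $(0,T]\times\overline D$. The solution of the second equation with this source agrees with it on $\omega$, and so restricts to $u_f^{(2)}$ on $M_2\setminus D$. Thus $u_f^{(1)}=u_f^{(2)}$ on $\omega\setminus D$, and $\Lambda_1=\Lambda_2$.

Apply Theorem 1. By Lemma 9(a) and (b), $\Phi_t=\mathrm{id}$ and $c=1$ on $\omega\setminus D$. Extend them to $D$ by these same values. ∎
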